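# A cat and mouse analysis of the Liouville property of automaton groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groups generated by automata of polynomial activity are classified by their degree $d$. Amir, Angel and Virág conjectured that symmetric random walks on these groups have the Liouville property up to degree two. It is shown that the critical degree is one. In degree at most one, every symmetric random walk with a finite second moment has entropy $O(n/\log\log n)$ at time $n$, and is therefore Liouville. In degree two the conjecture is false: on the quadratic mother group over three letters or more, every symmetric, finitely supported, generating random walk has nonconstant bounded harmonic functions and positive speed. Both proofs use a cat and mouse chain, in which the cat is the walk on a recurrent Schreier graph and the mouse moves only when the cat visits a sparse set of words.

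## 1. Introduction

A finite invertible automaton defines a group of automorphisms of the tree of words. Sidki [15] classified these automata by the number of words of length $k$ after which they are still active. This number grows either exponentially or like $k^d$, and in the second case $d$ is called the degree. Since the work of Bartholdi and Virág [6], random walks have been one of the main tools for these groups. A random walk is *Liouville* if all its bounded harmonic functions are constant, and a group generated by the support of such a walk is amenable.

In degree zero, Bartholdi, Kaimanovich and Nekrashevych [5] embedded the groups in universal ones, the *mother groups*, and found a Liouville walk on the latter. Amir, Angel, Matte Bon and Virág [1] then treated all symmetric finitely supported walks in that degree. Amir, Angel and Virág [2] defined mother groups of every degree and proved the Liouville property for a particular walk on those of degree one. They conjectured that the property holds up to degree two and fails beyond.

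Amir and Virág [4] obtained the failure from degree three on, by showing that the Schreier graph of the zero word becomes transient. In degree two this graph is recurrent (Amir, Angel and Virág [3]), which gives amenability by a theorem of Juschenko, Nekrashevych and de la Salle [9]. To our knowledge, two cases of the conjecture had remained open: general groups and walks in degree one, and degree two. The present paper proves the first and disproves the second.

### Cat and mouse chains

Litvak and Robert [11] studied a Markov chain $(C_n,M_n)$ whose first coordinate, the cat, is itself a Markov chain, and whose second coordinate, the mouse, moves only when the cat reaches it. Their method is to cut the path of the cat into cycles and to view the mouse as a random walk run on a clock given by an occupation time of the cat. See Prasolov, Foss and Shneer [14] for versions with more than two coordinates.

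A random walk $(g_n)$ on a mother group contains a chain of the same type.

- The cat $C_n$ is the image under $g_n$ of the infinite word $000\cdots$.
- The mouse $M_n$ is a second word, which the automaton reads after the whole of the first one. A generator can move it only if the cat has at most $d$ nonzero letters.

The mouse is thus triggered by the visits of the cat to a fixed set, instead of by meetings. No theorem of [11] is needed, but its point of view is used throughout. In degree two, the cat is recurrent and yet the mouse makes so many steps in the long cycles that the pair is transient.

### Outline of the paper

Section 2 defines the mother groups and the cat and mouse chain. It shows that transience of this chain produces a nonconstant bounded harmonic function on the group. The two regimes are then analyzed in turn.

1. *Linear activity.* In Section 3 the path of the cat is cut into cycles of two kinds. During each cycle, the rest of the word is moved by a group that behaves like one of degree zero. Counting the cycles gives a short description of $g_n$, and the Liouville property follows for every automaton group of degree at most one. See Theorem 1.

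2. *Quadratic activity.* Section 4 proves that the cat and mouse chain is transient in degree two for alphabets of at least three letters, and in every higher degree for all alphabets. See Theorem 2.

The critical degree is therefore determined. One mother group, that of degree two over two letters, is not decided by these arguments.

## 2. The mother groups and their cat and mouse chain

Let $X=\{0,\dots,m-1\}$ with $m\ge2$. Automorphisms of the tree of words act on the right. The *section* $g|_v$ of $g$ at a word $v$ is defined by $(vw)g=(vg)(w\,g|_v)$, so that
$$
(gh)|_v=g|_v\,h|_{vg},\qquad g|_{vw}=(g|_v)|_w. \tag{1}
$$
An *automaton group* is a group generated by a finite set closed under taking sections. It has degree at most $d$ if, for each generator $s$, the number of $v\in X^k$ with $s|_v\ne e$ is $O(k^d)$.

The *support* of a word $v$ is the set of positions of its nonzero letters. Its cardinality is denoted by $\nu(v)$ and its maximum by $\operatorname{top}(v)$, with $\operatorname{top}(v)=0$ if it is empty.

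**Definition 1.** Let $W_{-1}$ be the group of automorphisms that permute the first letter of a word and leave the others unchanged. For $j\ge0$, let $W_j$ be the set of automorphisms $g$ such that
$$
0g=0,\qquad g|_0=g,\qquad g|_x\in W_{j-1}\quad\text{for } x\in X\setminus\{0\}.
$$
The *mother group* $\mathcal M_{d,m}$ is the group generated by $\Sigma_d=W_{-1}\cup\dots\cup W_d$.

For $j\ge0$, $W_j$ is a finite group, isomorphic to $W_{j-1}\wr\operatorname{Sym}(m-1)$. If $s\in W_j$ and $v\in X^k$ with $k\ge1$, the definition gives
$$
\begin{cases}
s|_v\in W_{j-\nu(v)}&\text{if }\nu(v)\le j,\\
s|_v\in W_{-1}&\text{if }\nu(v)=j+1\text{ and }v_k\neq0,\\
s|_v=e&\text{otherwise.}
\end{cases} \tag{2}
$$
In particular $\mathcal M_{d,m}$ is an automaton group of degree $d$. Conversely, by the embedding theorem of [2], *every automaton group of degree at most $d$ is isomorphic to a subgroup of $\mathcal M_{d,m}$ for some $m$.*

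An element of $W_j$ can change the support of a word at one position only, the one following its $(j+1)$th nonzero letter. For $j=-1$ this means position $1$. Given $\tau\in\operatorname{Sym}(X)$, denote by $\alpha_{j,\tau}\in W_j$ the element that applies $\tau$ at this position and changes nothing else.

Let $\mu$ be a symmetric probability measure on $\mathcal M_{d,m}$, let $(\xi_n)$ be i.i.d. with law $\mu$, and put $g_n=\xi_1\cdots\xi_n$. Moments refer to the word length $|g|$ with respect to $\Sigma_d$, and $H$ denotes Shannon entropy. If $H(\xi_1)<\infty$, the walk is Liouville on the group generated by the support of $\mu$ if and only if $H(g_n)=o(n)$; see Derriennic [7] and Kaimanovich and Vershik [10]. The letter $c$ denotes positive constants that depend only on $d$, $m$ and $\mu$ and may change from line to line.

### Adding a mouse

Let $\mathcal S$ be the set of infinite words with finite support, and let $\mathcal S^*$ be the subset of those whose first letter is nonzero. For $u\in\mathcal S$ and $g\in\mathcal M_{d,m}$, the sections $g|_{u_1\cdots u_k}$ are eventually constant. This holds for generators by (2), and for products by (1). The limit $g|_u$ fixes the letter $0$, and hence preserves $\mathcal S^*$.

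Put $\mathcal S_0=\mathcal S$ and $\mathcal S_{p+1}=\mathcal S_p\times\mathcal S^*$. For $\omega\in\mathcal S_p$ and $w\in\mathcal S^*$, define inductively
$$
(\omega,w)g=(\omega g,\;w\,g|_\omega),\qquad g|_{(\omega,w)}=(g|_\omega)|_w .
$$
By (1), this is an action of $\mathcal M_{d,m}$ on each $\mathcal S_p$, and $(gh)|_\omega=g|_\omega\,h|_{\omega g}$. Let $\nu(\omega)$ be the total number of nonzero letters of $\omega$. For $s\in W_j$,
$$
s|_\omega\in W_{j-\nu(\omega)}\ \text{ if }\nu(\omega)\le j,\qquad s|_\omega=e\ \text{ otherwise.} \tag{3}
$$
The *cat and mouse chain* is the symmetric Markov chain on $\mathcal S_1$ given by
$$
(C_n,M_n)=(0^\infty,10^\infty)\,g_n .
$$

**Proposition 1 (Harmonic functions).** *Let $d\ge1$. Assume that $\mu$ is symmetric, has a finite first moment, and that its support generates $\mathcal M_{d,m}$. If $(C_n,M_n)$ is transient, there is a nonconstant bounded $\mu$-harmonic function on $\mathcal M_{d,m}$.*

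The proof exhibits a coordinate that eventually stops changing, an argument which goes back to [10] and was applied to germs by Erschler [8] and in [4]. Here it is used at the end of a line of $d$ mice.

*Proof.* Let $o=(0^\infty,10^\infty,\dots,10^\infty)\in\mathcal S_d$. The chain $(og_n)$ projects onto $(C_n,M_n)$, so it is transient. It is irreducible on the orbit of $o$. By symmetry, its Green function satisfies $\mathsf G(\omega,\omega')\le \mathsf G(\omega,\omega)<\infty$ on this orbit.

Every $\omega\in\mathcal S_d$ has $\nu(\omega)\ge d$, with equality for only $(m-1)^d$ points. By (3), $g|_\omega\in W_0$ for all $g$, and $g|_\omega\neq e$ for at most $(m-1)^d|g|$ points $\omega$. For $\omega$ in the orbit of $o$, one therefore has
$$
\sum_{n\ge0}\mathbb P\big(\xi_{n+1}|_{\omega g_n}\ne e\big)\le (m-1)^d\,\mathbb E|\xi_1|\;\mathsf G(\omega,\omega)<\infty .
$$
Hence, for every $g$, the sequence $(gg_n)|_o=g|_o\,g_n|_{og}$ is almost surely eventually constant. For $\sigma\in W_0$, the function
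$$
F_\sigma(g)=\mathbb P\Big(\lim_{n\to\infty}(gg_n)|_o=\sigma\Big)
$$
is bounded and harmonic.

Suppose that all these functions are constant. By Lévy's zero–one law, $F_\sigma(g_n)$ converges to the indicator of the event $\{\lim g_n|_o=\sigma\}$. Thus $F_\sigma\equiv1$ for some $\sigma$. Take $\tau\neq\mathrm{id}$. The element $\alpha_{d,\tau}$ fixes $o$, and its section at $o$ is $\alpha_{0,\tau}\ne e$. Consequently $(\alpha_{d,\tau}g_n)|_o$ converges to $\alpha_{0,\tau}\sigma\neq\sigma$, so $F_\sigma(\alpha_{d,\tau})=0$. This is a contradiction. ∎

## 3. Linear activity

In this section $d=1$, and $\mu$ is symmetric with a finite second moment. Its support need not generate $\mathcal M_{1,m}$.

The cat will be a word of length $k$, and the mouse the block of the next $\ell$ letters. The entropy of $g_n$ will be bounded by the number of times that words travel between two distant parts of their level. Such crossings are controlled by the energy
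$$
\mathcal E(f)=\sum_{v\in X^r}\sum_{s\in\Sigma_1}\big(f(vs)-f(v)\big)^2,\qquad f:X^r\to\mathbb R .
$$

### Counting crossings

Resistance lower bounds for these graphs were obtained in [3] by a weighted Nash-Williams method. The version needed here follows from an explicit test function.

**Lemma 1.** *For $0\le a\le r-2$, there is $f:X^r\to[0,1]$ such that $f(v)=0$ if $\operatorname{top}(v)\le a$, $f(v)=1$ if $\operatorname{top}(v)=r$, and $\mathcal E(f)\le c/(r-a)$.*

*Proof.* Let $\kappa=(m-1)/m$. Define $\theta$ on finite words by $\theta(\varnothing)=0$ and
$$
\theta(v0)=\kappa\,\theta(v),\qquad \theta(vx)=1-\theta(v)/m\quad(x\ne0).
$$
This function takes values in $[0,1]$ and depends only on the length and the support. On a word of length $t$ with support $\{i\}$, it equals $\kappa^{t-i}$. For $t\ge1$, let $B_t$ be the set of $v\in X^t$ with $v_t\ne0$ and $\nu(v)\le2$. Then
$$
\sum_{v\in B_t}(1-\theta(v))^2\le \sum_{i\ge0}\kappa^{2i}\le c. \tag{4}
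$$

Let $E_t$ be the energy of $\theta$ on $X^t$, and take $v\in X^t$, $x\in X$ and $s\in\Sigma_1$, with $t\ge1$. Suppose first that $s$ changes the support of $vx$ at position $t+1$. Then $v\in B_t$, the support is unchanged elsewhere, and
$$
|\theta((vx)s)-\theta(vx)|=1-\theta(v).
$$
Otherwise this difference is $|\theta(vs)-\theta(v)|$ multiplied by $\kappa$ if $x=0$, and by $1/m$ if $x\neq0$. Since $\kappa^2+(m-1)/m^2=\kappa$, relation (4) gives $E_{t+1}\le\kappa E_t+c$. The sequence $(E_t)$ is thus bounded.

Now put $\Phi(0^r)=0$ and, for $v\in X^r$ with $\operatorname{top}(v)=t\ge1$,
$$
\Phi(v)=t-\theta(v_1\cdots v_{t-1})\in[t-1,t].
$$
The pairs $(v,s)$ with $\operatorname{top}(v)=\operatorname{top}(vs)=t$ contribute at most $(m-1)E_{t-1}$ to $\mathcal E(\Phi)$.

If the two tops are different, they are $t$ and $t+1$ for some $t$. When $t\ge1$, the first $t$ letters of $v$ form a word $u\in B_t$, and
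$$
|\Phi(vs)-\Phi(v)|=(1+1/m)\,\theta(u_1\cdots u_{t-1})=(m+1)(1-\theta(u)).
$$
By (4), these pairs contribute at most $c$ for each $t$. The same bound is clear for $t=0$.

The function $f=\min\{1,(\Phi-a)^+/(r-a-1)\}$ has the required boundary values. Only pairs whose larger top exceeds $a$ contribute to its energy, so $\mathcal E(f)\le c\,(r-a)/(r-a-1)^2\le c/(r-a)$. ∎

Fix a shortest word over $\Sigma_1$ for each element of the group. Concatenating the words of $\xi_1,\dots,\xi_n$ gives $g_n=s_1\cdots s_T$. The $s_i$ will be called *moves* and the $\xi_t$ *steps*. The *trajectory* of $v\in X^r$ is $v(i)=vs_1\cdots s_i$, for $0\le i\le T$.

Given $f:X^r\to[0,1]$, keep only the terms of the sequence $(f(v(i)))$ that equal $0$ or $1$. A *crossing* is the part of the trajectory between two consecutive such terms with different values. Let $N_v(f)$ be the number of crossings, and $N(f)=\sum_{v\in X^r}N_v(f)$. The idea of bounding such counts by capacities is taken from [1] and from Matte Bon, Nekrashevych and Zheng [13].

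**Lemma 2.** *For every $f:X^r\to[0,1]$, one has $\mathbb E N(f)\le30\,n\,\mathbb E|\xi_1|^2\,\mathcal E(f)$.*

*Proof.* Let $\Delta_t(v)$ be the total variation of $f$ along the trajectory of $v$ during step $t$. Each group element permutes $X^r$, so the Cauchy–Schwarz inequality gives
$$
\sum_v\Delta_t(v)^2\le|\xi_t|^2\,\mathcal E(f). \tag{5}
$$
Call step $t$ *rough* for $v$ if $\Delta_t(v)\ge1/3$. A rough step shares a move with at most $\Delta_t(v)+2\le21\Delta_t(v)^2$ crossings. By (5), the expected total number of crossings that meet a rough step is at most $21\,n\,\mathbb E|\xi_1|^2\mathcal E(f)$.

During any other crossing, the chain $(vg_t)$ visits both $F_0=\{f\le1/3\}$ and $F_1=\{f\ge2/3\}$. The crossing therefore contains a time $t<n$ at which this chain is in one of the two sets and then reaches the other one before returning. Distinct crossings give distinct times.

The chain is reversible for the counting measure on $X^r$. Summed over $v$, the expected number of such times is thus at most $2n$ times the effective conductance between $F_0$ and $F_1$. By Dirichlet's principle (see Lyons and Peres [12], Chapter 2), applied to $\min\{1,(3f-1)^+\}$, and by (5), this conductance is at most $\frac92\mathbb E|\xi_1|^2\mathcal E(f)$. Adding the two contributions gives the bound. ∎

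### Cycles of the cat

While the cat avoids $0^k$, the mouse is moved by $W_{-1}$ and $W_0$, which generate a group of degree zero. While the last letter of the cat is $0$, the mouse is moved by $W_0$ and $W_1$, which act in degree zero after the first nonzero letter. The cat seldom switches between these two regimes, so one can afford to record the full action on the mouse once per cycle.

Fix $k\ge2$ and $\ell\ge3$. Let $f_1$ be the function of Lemma 1 for $(r,a)=(k,0)$, and $f_2$ the one for $(r,a)=(k+\ell,k+1)$.

**Lemma 3.** *Given $k$ and $\ell$, the element $g_n$ can be recovered from a string, over a finite alphabet depending only on $m$, of length at most*
$$
c\,\big(m^{k+\ell}+m^\ell N(f_1)+N(f_2)\big).
$$

*Proof.* An automorphism is determined by its action on $X^k$ and its sections at the words of $X^k$. The action is described by one permutation of $X$ for each word of length less than $k$, hence by at most $m^k$ symbols. For $v\in X^k$, relation (1) gives
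$$
g_n|_v=\prod_{i=1}^T s_i|_{v(i-1)} .
$$
Cut $\{1,\dots,T\}$ into at most $N_v(f_1)+1$ intervals, called *cycles*, on each of which $f_1(v(i-1))$ omits the value $0$ or omits the value $1$. Let $h$ be the product of the factors of one cycle. There are two cases.

(i) *The value $0$ is omitted.* Then $v(i-1)\ne0^k$, so by (2) all factors belong to $W_{-1}\cup W_0$. Record the action of $h$ on $X^\ell$ and the sections $h|_w$ for all $w\in X^\ell$.

(ii) *The value $0$ occurs, and the value $1$ is omitted.* Then the last letter of $v(i-1)$ is $0$, so by (2) all factors belong to $W_0\cup W_1$. It follows that $0h=0$ and $h|_0=h$. Thus $h$ is determined by its action on the words that start with a nonzero letter. Record the action of $h$ on $X^\ell$ and the sections $h|_w$ for the $w\in X^\ell$ with $w_1\ne0$.

In both cases the record determines $h$. It remains to write the recorded sections economically.

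Let $w(i)$ be the successive images of $w$ under the factors of the cycle. Then $v(i)w(i)$ is a piece of the trajectory of a word of $X^{k+\ell}$ that starts with $v$, and distinct words $w$ give distinct trajectories. The section $h|_w$ is the product, over the cycle, of the elements
$$
\big(s_i|_{v(i-1)}\big)\big|_{w(i-1)} .
$$
In case (ii), the first letter of $w(i)$ remains nonzero throughout the cycle. By (2), in both cases, each nontrivial element in this product is of one of two types.

- It belongs to $W_{-1}$, and the last letter of $w(i-1)$ is nonzero. Then $f_2(v(i-1)w(i-1))=1$.
- It belongs to $W_0$, and $w(i-1)$ has no nonzero letter after its first position. Then $f_2(v(i-1)w(i-1))=0$.

Multiply out consecutive elements of the same type in the finite group $W_{-1}$ or $W_0$. This writes $h|_w$ as a word over $W_{-1}\cup W_0$ whose length is at most one plus the number of crossings of $f_2$ in that piece of trajectory.

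There are at most $m^k+N(f_1)$ cycles altogether. The total length of all these words is therefore at most $m^\ell(m^k+N(f_1))+N(f_2)$. The action on $X^\ell$, the case and the separators take at most $c\,m^\ell$ further symbols per cycle. ∎

**Theorem 1 (Liouville property in degree one).** *Let $G$ be an automaton group of degree at most one, and let $\mu$ be a symmetric probability measure on $G$ with a finite second moment. Then*
$$
H(g_n)=O\Big(\frac{n}{\log\log n}\Big).
$$
*In particular, every bounded $\mu$-harmonic function on the group generated by the support of $\mu$ is constant.*

*Proof.* By the embedding theorem, one may regard $\mu$ as a measure on some $\mathcal M_{1,m}$. Its second moment remains finite.

A random string $Z$ of length $L$ over an alphabet of size $D$ satisfies
$$
H(Z)\le(\mathbb EL+1)\log(D+1). \tag{6}
$$
This is Gibbs' inequality for the probability measure that gives mass $(D+1)^{-j-1}$ to each string of length $j$. In particular $H(\xi_1)<\infty$. Lemmas 1, 2 and 3 now give
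$$
H(g_n)\le c\Big(m^{k+\ell}+\frac{m^\ell\,n}{k}+\frac n\ell\Big).
$$
For large $n$, choose $k=\lfloor\frac12\log_m n\rfloor$ and $\ell=\lfloor\frac12\log_m k\rfloor$. The right-hand side is then at most $c(\sqrt{nk}+n/\sqrt k+n/\ell)$, which is $O(n/\log\log n)$. The entropy criterion gives the last assertion. ∎

## 4. Quadratic activity

In degree two a new phenomenon appears. At every word with exactly one nonzero letter, the cat lets the mouse take any step of the walk of degree zero. There are infinitely many such words.

The following heuristic, which is not used in the proof, shows the effect for $m=3$. By its $J$th return to $0^\infty$, the cat has visited at least of the order of $\sqrt J$ of these words, about $J$ times each. The mouse has then made at least $J^{3/2}$ steps. After $N$ steps, the walk of degree zero is at its starting point with probability of order $N^{-\beta}$, where $\beta=\log3/\log(9/2)>2/3$. Since $\sum_J J^{-3\beta/2}<\infty$, the pair should return only finitely many times.

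### The network of supports

Put $q=m-1$. For $j\ge0$, let $\mathcal N_j$ be the following network on the finite sets of positive integers. For $p\notin A$, an edge joins $A$ and $A\cup\{p\}$ if
$$
p=1,\qquad\text{or}\qquad p-1\in A\ \text{ and }\ |A\cap[1,p-1]|\le j+1 .
$$
Its conductance is $q^{|A|+1}$, the number of words with support $A\cup\{p\}$. These edges are the changes of support allowed by $\Sigma_j$.

Let $\mathcal N_j(k)$ be the restriction of $\mathcal N_j$ to the subsets of $[1,k]$. On any network, $\mathcal D(f)$ denotes the sum over the edges of the conductance times the squared increment of $f$. Let $\varrho_j(k)$ be the largest effective resistance in $\mathcal N_j(k)$, that is, the smallest constant such that
$$
(f(A)-f(A'))^2\le\varrho_j(k)\,\mathcal D(f)
$$
for all $A,A'\subset[1,k]$ and all functions $f$ on $\mathcal N_j(k)$. Upper bounds for such resistances were first obtained in [4]. A proof of those needed here is included.

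**Lemma 4.** *For $k\ge1$, one has $\varrho_0(k)\le(m/(m-1))^k$ and $\varrho_1(k)\le c\,k^2$.*

*Proof.* For $k\ge2$, the network $\mathcal N_0(k)$ consists of two copies of the graph $\mathcal N_0(k-1)$, joined by the edge from $\{k-1\}$ to $\{k-1,k\}$. It is therefore connected. An edge incident to $A$ has resistance at most $q^{-|A|}$. Any self-avoiding path thus has resistance at most $\sum_{A\subset[1,k]}q^{-|A|}=(1+1/q)^k$, which is the first bound.

For the second bound, it is enough to treat $m=2$, where all conductances take their smallest value $1$. Two kinds of subgraphs of $\mathcal N_1$ are used.

(a) For a finite set $V\subset(a,\infty)$, the map $D\mapsto D\cup V$ embeds $\mathcal N_1(a)$, and hence $\mathcal N_0(a)$.

(b) For $a\ge1$ and a finite set $V\subset(a+r,\infty)$, the map $D\mapsto\{a\}\cup(a+D)\cup V$ embeds $\mathcal N_0(r)$.

Let $w$ be the least integer with $2^w\ge16k$, and assume that $k$ is large enough for $b=k-w-2$ to be positive. Fix $A\subset[1,k]$ and a function $f$ on $\mathcal N_1(k)$. The idea is to slide a window of $w$ random positions from left to right. For $1\le a\le b$, let $U_a$ be a uniform random subset of $[a+2,a+w+1]$, and put
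$$
V_a=\{a+1\}\cup U_a\cup\Big(\big(A\cap[a+w+2,k]\big)\,\triangle\,\{a+w+2\}\Big).
$$
Define
$$
x_a=\mathbb Ef(\{a\}\cup V_a),\qquad y_a=\mathbb Ef(V_a),\qquad x_{b+1}=f(\{b+1\}).
$$

The sets $A$ and $\{1\}\cup V_1$ agree outside $[1,w+3]$. By (a) and the first bound,
$$
(f(A)-x_1)^2\le2^{w+3}\,\mathcal D(f).
$$

For $a<b$, the sets $V_a$ and $\{a+1\}\cup V_{a+1}$ both have minimum $a+1$, and they agree outside $[a+2,a+w+3]$. Likewise $V_b$ and $\{b+1\}$ agree outside $[b+2,k]$. By (b), for $1\le a\le b$,
$$
(y_a-x_{a+1})^2\le2^{w+2}\,\mathcal D'_a ,
$$
where $\mathcal D'_a$ is the part of $\mathcal D(f)$ carried by the edges whose two ends have minimum $a+1$.

Finally, for each of the $2^w$ values of $V_a$, the sets $\{a\}\cup V_a$ and $V_a$ lie in a copy of $\mathcal N_1(a)$ of type (a). These copies are disjoint, so Jensen's inequality gives
$$
(x_a-y_a)^2\le2^{-w}\varrho_1(a)\,\mathcal D''_a ,
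$$
where $\mathcal D''_a$ is the part of $\mathcal D(f)$ carried by the edges whose two ends $E$ satisfy $\max(E\triangle A)=a+w+2$.

Both $\sum_a\mathcal D'_a$ and $\sum_a\mathcal D''_a$ are at most $\mathcal D(f)$. Write $\varrho^*=\max_{a<k}\varrho_1(a)$. The Cauchy–Schwarz inequality yields
$$
|f(A)-f(\{b+1\})|\le\Big(\sqrt{2^{w+3}}+\sqrt{k\,2^{w+2}}+\sqrt{k\,2^{-w}\varrho^*}\Big)\sqrt{\mathcal D(f)} .
$$
The set $\{b+1\}$ does not depend on $A$, and $16k\le2^w<32k$. Hence
$$
\sqrt{\varrho_1(k)}\le64k+\tfrac12\sqrt{\varrho^*}
$$
for all large $k$. The second bound follows by induction on $k$. ∎

### Escape of the mouse

The escape is organized in alternating stages. First the mouse advances by one level, with the effort shared among many positions of the cat. Then the cat spreads over more positions, with the effort shared among many positions of the mouse.

**Proposition 2 (Transience).** *Let $d\ge2$ and $m\ge2$, with $(d,m)\ne(2,2)$. If $\mu$ is symmetric and its support generates $\mathcal M_{d,m}$, then $(C_n,M_n)$ is transient.*

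*Proof.* Let $F$ be a finitely supported function on the orbit of $(0^\infty,10^\infty)$, extended by zero to $\mathcal S_1$. Each element of $\Sigma_d$ is a product of elements of the support of $\mu$. Therefore
$$
\sum_{\omega\in\mathcal S_1}\sum_{s\in\Sigma_d}\big(F(\omega s)-F(\omega)\big)^2\le c\sum_{\omega\in\mathcal S_1}\mathbb E\big(F(\omega\xi_1)-F(\omega)\big)^2. \tag{7}
$$
For finite sets $A$ and $B$, let $\Omega(A,B)$ be the set of pairs $(u,w)\in\mathcal S_1$ such that $u$ has support $A$ and $w$ has support $\{1\}\cup(1+B)$. It has $q^{|A|+|B|+1}$ elements. Let $f(A,B)$ be the average of $F$ over this set.

Consider the network on the pairs $(A,B)$ with two families of edges.

- *Cat edges.* For each $B$, there is a copy of $\mathcal N_1$ in the first coordinate, with conductances multiplied by $q^{|B|}$.
- *Mouse edges.* For each $i\ge1$, there is a copy of $\mathcal N_{d-2}$ in the second coordinate, the first coordinate being $\{i\}$.

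Each edge joins two classes $\Omega^-$ and $\Omega^+$, the second having one more nonzero letter, and its conductance is at most $|\Omega^+|$. Erasing this letter maps the uniform law on $\Omega^+$ to the uniform law on $\Omega^-$.

For each $\omega\in\Omega^+$, the erasure is performed by a generator $\alpha_{j,\tau}\in\Sigma_d$. For a cat edge one has $j\le1$. For a mouse edge, the erased letter follows a nonzero letter, and the number of nonzero letters before it is at most $2+(d-1)$, so that $j\le d$. Distinct edges involve distinct pairs of points. By Jensen's inequality, $\mathcal D(f)$ is thus at most the left-hand side of (7).

For $\ell\ge0$, put $k_\ell=\lceil m^{2\ell/5}\rceil$. Take independent random variables $I_\ell$ and $B_\ell$, $\ell\ge0$, with $I_\ell$ uniform on $\{1,\dots,k_\ell\}$ and
$$
\mathbb P(B_\ell=B)=q^{|B|}m^{-\ell},\qquad B\subset[1,\ell].
$$
Define
$$
z_\ell=\mathbb Ef(\{I_\ell\},B_\ell),\qquad z'_\ell=\mathbb Ef(\{I_\ell\},B_{\ell+1}).
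$$
The $k_\ell$ copies of $\mathcal N_{d-2}(\ell+1)$ indexed by the values of $I_\ell$ are disjoint, so
$$
(z_\ell-z'_\ell)^2\le\frac{\varrho_{d-2}(\ell+1)}{k_\ell}\,\mathcal D(f). \tag{8}
$$
The copies of $\mathcal N_1(k_{\ell+1})$ indexed by the values $B$ of $B_{\ell+1}$ are also disjoint. The factor $q^{|B|}$ in their conductances cancels the one in the law of $B_{\ell+1}$, so
$$
(z'_\ell-z_{\ell+1})^2\le\frac{\varrho_1(k_{\ell+1})}{m^{\ell+1}}\,\mathcal D(f). \tag{9}
$$

Lemma 4 shows that $\varrho_{d-2}(\ell)\le c\,m^{3\ell/8}$ in all the cases considered. Indeed, if $m\ge3$ then $m/(m-1)\le3/2<3^{3/8}\le m^{3/8}$, and if $d\ge3$ then $\varrho_{d-2}(\ell)\le\varrho_1(\ell)\le c\,\ell^2$. The coefficient in (8) is therefore at most $c\,m^{-\ell/40}$. By Lemma 4 again, the coefficient in (9) is at most $c\,m^{-\ell/5}$.

Since $f$ has finite support and $k_\ell\to\infty$, one has $z_\ell\to0$. Also $z_0=f(\{1\},\varnothing)$. Summing the square roots of (8) and (9), and using (7), gives
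$$
f(\{1\},\varnothing)^2\le c\sum_{\omega\in\mathcal S_1}\mathbb E\big(F(\omega\xi_1)-F(\omega)\big)^2. \tag{10}
$$

The finite set $\Omega(\{1\},\varnothing)$ lies in the orbit of $(0^\infty,10^\infty)$, as one sees by applying an element of $W_0$ and then one of $W_{-1}$. If the chain were recurrent, there would be finitely supported functions $F$ equal to $1$ on this set and with arbitrarily small Dirichlet energy; see [12], Chapter 2. This is excluded by (10). ∎

**Theorem 2 (Failure of the Liouville property from degree two).** *Let $d\ge2$ and $m\ge2$, with $(d,m)\ne(2,2)$. Let $\mu$ be a symmetric probability measure with a finite first moment whose support generates $\mathcal M_{d,m}$. Then there is a nonconstant bounded $\mu$-harmonic function on $\mathcal M_{d,m}$, and*
$$
\lim_{n\to\infty}\frac{\mathbb E|g_n|}{n}>0 .
$$

*Proof.* The first assertion follows from Propositions 1 and 2. By (6), $H(\xi_1)<\infty$ and $H(g_n)\le c\,(\mathbb E|g_n|+1)$. The entropy criterion gives $\lim H(g_n)/n>0$, and the second assertion follows. ∎

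**Remark.** For $m\ge3$, the groups $\mathcal M_{2,m}$ are amenable and their Schreier graph at $0^\infty$ is recurrent, by [3]. Theorem 2 shows that this recurrence does not imply the Liouville property, even for automata of polynomial activity. For $(d,m)=(2,2)$, the bound $\varrho_0(\ell)\le2^\ell$ is too weak to make both (8) and (9) summable, and no claim is made about that group.
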